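# Generic semipositivity of the cotangent sheaf in positive characteristic

Claude

*Autonomous unpublished manuscript*

> **Abstract.** Let $X$ be a normal $\mathbf Q$-factorial projective variety of characteristic $p>0$ which is not uniruled. We prove that $c_1(Q)+K_X/(p-1)$ is pseudo-effective for every torsion-free quotient $Q$ of the cotangent sheaf, and that the corresponding statement holds for all Frobenius pull-backs. There is no restriction on $p$ or on the dimension, and the constant is optimal. We deduce the Campana–Păun criterion for a non-uniruled variety to be of general type, strong semistability of the tangent sheaf when $K_X\equiv0$, and an inequality of Miyaoka type for $c_2$.

Miyaoka [Mi1] proved that the cotangent bundle of a non-uniruled complex projective manifold has no quotient of negative degree with respect to a polarization. Campana and Păun [CP] extended this to movable curve classes. They also showed that a manifold is of general type as soon as a tensor power of its cotangent bundle contains a big line bundle. In characteristic $p$ these statements are false as they stand, and the problem is to determine what remains of them.

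Even the case of a non-uniruled $n$-fold with $K_X\equiv0$ was only partly understood. Langer [L2, Cor. 3.3] proved semistability of the tangent bundle for $p\ge(n-1)(n-2)$. Recently Baudin, Patakfalvi and Zhang [BPZ, Rem. 1.7(c)] explained how to remove this bound if resolution of singularities is assumed. In this paper we prove a sharp form of generic semipositivity for arbitrary $K_X$, $p$ and $n$, without resolution.

**Statement of the results.**

We work over an algebraically closed field $k$ of characteristic $p>0$, and $F$ denotes the absolute Frobenius. An $n$-dimensional variety is *uniruled* if it is rationally dominated, possibly inseparably, by $W\times\mathbf P^1$ with $\dim W=n-1$. On a normal variety we take first Chern classes on the smooth locus. If $R$ is a representation of $GL_n$, we let $R(\Omega_X)$ be the associated vector bundle on the smooth locus of $X$.

**(1) Main Theorem.** *Let $X$ be a normal $\mathbf Q$-factorial projective variety of dimension $n$ which is not uniruled. Let $e\ge0$ and $m\ge1$.*

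1. *If $Q$ is a torsion-free quotient of $F^{e*}\Omega_X$, then*
$$\frac{1}{p^e}\,c_1(Q)+\frac1{p-1}\,K_X$$
*is pseudo-effective.*
2. *If $Q$ is a torsion-free quotient of $\Omega_X^{\otimes m}$ of rank $r$, then $c_1(Q)+\frac{rm}{p-1}K_X$ is pseudo-effective.*
3. *Let $R$ be a polynomial representation of $GL_n$, homogeneous of degree $m$, for instance a tensor or symmetric power. If $A$ is a rank-one subsheaf of $R(\Omega_X)$, then $\frac{mp}{p-1}K_X-c_1(A)$ is pseudo-effective. In particular, if $A$ is big then so is $K_X$.*

**Comments.**

- The constant $1/(p-1)$ in Item 1 is optimal for every $p$ and every $n\ge2$, even among smooth varieties. Non-uniruledness cannot be replaced by pseudo-effectivity of $K_X$. See (III.5) and (III.6).
- Two of our constructions are classical. The quotient by a positive foliation comes from Miyaoka's proof [Mi1, S2] and is used in [L2]. The inseparable cover defined by a subsheaf which destabilizes a Frobenius pull-back was used by Shepherd-Barron [S1] for rank-two bundles on surfaces. Inseparable covers also underlie the conditional argument indicated in [BPZ].
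- The difficulty is that the positive part of $T_X$ may become visible only after Frobenius pull-back, and then it defines no foliation. The new point is a monotonicity property. If a cover of the above kind lowers the canonical degree by $(p-1)q$, it lowers the degree of the positive part by at most $q$. Hence a violation of Item 1 persists along a sequence of such covers, and we can continue until a foliation appears.

**Plan of the paper.** In Section I we introduce slopes over the perfect closure of the function field, and we treat a positive subsheaf which is defined before Frobenius pull-back. In Section II we reduce the theorem to this case. Section III contains applications and examples. Two technical results, on tensor products and on uniruledness of singular varieties, are proved in Section IV.

## I. The case of a subsheaf of the tangent sheaf.

In Sections I and II, $X$ is as in the Main Theorem. We fix a *movable class* $\alpha$, by which we mean a linear form on $N^1(X)_{\mathbf R}$ which is non-negative on effective divisors. A divisor class is pseudo-effective if and only if all movable classes are non-negative on it.

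### I.1. Inseparable models.

Let $L_0:=k(X)$, and let $\mathbf L$ be its perfect closure.

**(I.1.1) Definition.** *A* model *is a field $L$ with $L_0^{p^e}\subset L\subset L_0^{1/p^e}$ for some $e$. We let $X_L$ be the normalization of $(X,\mathcal O_X^{p^e})$ in $L$.*

The normal projective variety $X_L$ does not depend on $e$. An inclusion $L\subset M$ gives a finite purely inseparable morphism $X_M\to X_L$, along which pull-back identifies $\mathbf Q$-divisors. This identification respects effectivity and $\mathbf Q$-linear and numerical equivalence. Thus every $X_L$ is $\mathbf Q$-factorial, and $\alpha$ defines a degree
$$\deg E:=c_1(E)\cdot\alpha$$
for sheaves on any $X_L$. The degree is invariant under pull-back to a larger model, and $\deg F^*E=p\deg E$.

No $X_L$ is uniruled, because it dominates a Frobenius twist of $X$. We write $\Omega_L$ and $T_L$ for its cotangent and tangent sheaves, and we set
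$$\kappa(L):=K_{X_L}\cdot\alpha .$$
The models may be very singular even if $X$ is smooth, so we need the following result. It is proved in Section IV.

**(I.1.2) Proposition.** *A normal $\mathbf Q$-factorial projective variety whose canonical divisor is not pseudo-effective is uniruled. In particular $\kappa(L)\ge0$ for every model $L$.*

From now on we disregard closed subsets of codimension at least two in the $X_L$. Thus these varieties are treated as smooth, torsion-free sheaves as vector bundles, and saturated subsheaves as subbundles.

We recall the theory of morphisms of height one [E]. A *foliation* on $X_M$ is a saturated subsheaf of $T_M$ closed under Lie brackets and $p$-th powers. Taking fields of constants gives a bijection between foliations and subfields $L$ with $M^p\subset L\subset M$. The foliation corresponding to $L$ is the dual of $\Omega_{M/L}:=\Omega_{X_M/X_L}$. If $\pi\colon X_M\to X_L$ is the associated morphism, there is an exact sequence of vector bundles
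$$0\to\Omega_{M/L}^*\to T_M\to\pi^*T_L\to F^*\Omega_{M/L}^*\to0 .\tag{I.1.3}$$
Taking degrees we get
$$\kappa(L)=\kappa(M)+(p-1)\deg\Omega_{M/L}.\tag{I.1.4}$$

### I.2. Slopes.

Let $E$ be a non-zero torsion-free sheaf on some $X_L$, and let $E_\infty$ be its generic fiber tensored with $\mathbf L$. A subspace $V\subset E_\infty$ is defined over some model $M\supset L$, where it determines a saturated subsheaf of the pull-back of $E$. We denote this subsheaf by $V$ and the quotient by $E/V$. Their degrees do not depend on $M$.

Let $\mu^+(E)$ be the supremum of the slopes $\deg V/\dim V$ of the non-zero subspaces, and let $\mu^-(E)$ be the infimum of the slopes of the non-zero quotients. For complete intersection classes these are the invariants $L_{\max}$ and $L_{\min}$ of [L1].

The supremum $\mu:=\mu^+(E)$ is finite, because $E$ embeds in a sum of copies of an ample line bundle. It is attained, by the following argument (compare [GKP]). We have
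$$\deg(V+W)+\deg(V\cap W)\ge\deg V+\deg W .$$
Let $r$ be the largest dimension in which slopes come arbitrarily close to $\mu$. Choose $\eta>0$ such that all subspaces of larger dimension have slope less than $\mu-\eta$. If $V\ne W$ had dimension $r$ and slopes greater than $\mu-\eta/2$, we would get
$$\deg(V+W)>\mu\dim(V+W)-r\eta>(\mu-\eta)\dim(V+W),$$
a contradiction. So there is only one such subspace, and its slope is $\mu$.

As usual it follows that $E_\infty$ has a Harder–Narasimhan filtration, with first slope $\mu^+(E)$ and last slope $\mu^-(E)$. We call it the *strong filtration* of $E$. Its terms need not be defined over $L$. The next statement follows from the definitions, from non-negativity of $\alpha$ on effective divisors, and from bijectivity of Frobenius on $\mathbf L$.

**(I.2.1).** *Let $E$, $E'$ be non-zero torsion-free sheaves on a model.*

1. *$\mu^+(E^*)=-\mu^-(E)$ and $\mu^\pm(F^*E)=p\,\mu^\pm(E)$.*
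2. *If there is a non-zero map $E\to E'$, then $\mu^-(E)\le\mu^+(E')$. If it is generically surjective, then $\mu^-(E)\le\mu^-(E')$.*
3. *An extension of two sheaves with $\mu^-\ge0$ has $\mu^-\ge0$.*

We also need a version of the theorem of Ramanan and Ramanathan [RR]. Since $\alpha$ is an arbitrary movable class, we give the proof in Section IV.

**(I.2.2) Proposition.** *Let $E$, $E'$ have ranks $r$, $s$, and let $R$ be a polynomial representation of $GL_r\times GL_s$ of bidegree $(a,b)$, with $a+b>0$. Then*
$$\mu^+(R(E,E'))\le a\,\mu^+(E)+b\,\mu^+(E').$$
*In particular, by duality, $\mu^-(E\otimes E')\ge\mu^-(E)+\mu^-(E')$.*

### I.3. Positive subsheaves.

**(I.3.1) Proposition.** *Let $L$ be a model, and let $N\subset T_L$ be a saturated subsheaf on $X_L$ which is zero or satisfies $\mu^-(N)\ge0$. Then*
$$(p-1)\deg N\le\kappa(L).$$

**Proof.** For $N=0$ this is (I.1.2). Otherwise we enlarge $N$ to a foliation. If $N$ is not closed under brackets, the bracket gives a non-zero $\mathcal O$-linear map
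$$N\otimes N\to T_L/N.$$
If $N$ is closed under brackets but not under $p$-th powers, the $p$-th power gives a non-zero $\mathcal O$-linear map
$$F^*N\to T_L/N.$$
In either case let $N'/N$ be the saturation of the image. By (I.2.1) and (I.2.2) we have $\mu^-(N'/N)\ge0$. Hence $\mu^-(N')\ge0$ and $\deg N'\ge\deg N$.

After finitely many steps we reach a foliation $\mathcal G$ with $\deg\mathcal G\ge\deg N$. Its field of constants $L'$ is a model, and (I.1.2) and (I.1.4) give
$$0\le\kappa(L')=\kappa(L)-(p-1)\deg\mathcal G .$$
**q.e.d.**

## II. Proof of the main theorem.

For a model $L$ set
$$P(L):=\max\{\deg V\mid V\subset(T_L)_\infty\}\ \ge 0.$$
The maximum is attained by the *positive part* of $T_L$, that is, the largest term of the strong filtration all of whose slopes are positive. The Main Theorem will follow from the next inequality.

**(II.1) Proposition.** $(p-1)P(L_0)\le K_X\cdot\alpha$.

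We need two lemmas. The first produces a cover from a term of a strong filtration which does not descend.

**(II.2) Lemma.** *Let $E$ be a torsion-free sheaf on $X_L$. Let $N\subset E_\infty$ be a subspace which is not defined over $L$, and suppose that*
$$\gamma:=\mu^-(N)-\mu^+(E/N)>0 .$$
*Then there is a model $M\supsetneq L$ with $M^p\subset L$ and $\mu^-(\Omega_{M/L})\ge\gamma$. In particular*
$$\kappa(M)\le\kappa(L)-(p-1)\gamma .$$

**Proof.** Choose an $L$-basis of the generic fiber of $E$, ordered so that $N$ is the graph of a matrix $(a_{ij})$ with entries in $\mathbf L$. Then $N$ is defined over a model containing $L$ if and only if that model contains all the $a_{ij}$.

Let $h\ge1$ be the least integer such that all $a_{ij}^{p^h}$ lie in $L$. Replace $E$ and $N$ by their pull-backs under $F^{h-1}$. This raises the entries to the power $p^{h-1}$ and multiplies $\gamma$ by $p^{h-1}$. So we may assume $h=1$.

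Set $M:=L(a_{ij})$, and let $\pi\colon X_M\to X_L$ be the projection. Then $M\ne L$, $M^p\subset L$, and $N$ is a subbundle of $\pi^*E$. The bundle $\pi^*E$ carries the canonical relative connection
$$\nabla\colon\pi^*E\to\pi^*E\otimes\Omega_{M/L},$$
for which local sections of $E$ are horizontal. The second fundamental form of $N$ is an $\mathcal O$-linear map
$$N\otimes(\pi^*E/N)^*\to\Omega_{M/L}.$$
At the generic point its matrix is $(da_{ij})$. Since the $a_{ij}$ generate $M$ over $L$, this map is generically surjective. Thus $\mu^-(\Omega_{M/L})\ge\gamma$ by (I.2.1) and (I.2.2). Finally $\Omega_{M/L}$ has positive rank, so its degree is at least $\gamma$, and the last assertion follows from (I.1.4). **q.e.d.**

The second lemma is the monotonicity property.

**(II.3) Lemma.** *Let $L\subsetneq M$ be models with $M^p\subset L$ and $\mu^-(\Omega_{M/L})\ge0$. Then*
$$(p-1)P(M)-\kappa(M)\ \ge\ (p-1)P(L)-\kappa(L).$$

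**Proof.** Let $N$ be the positive part of $T_L$. Since
$$\mu^+(F^*\Omega_{M/L}^*)=-p\,\mu^-(\Omega_{M/L})\le0,$$
the last map of (I.1.3) vanishes on $N$. Hence $N$ is contained in the subbundle $T_M/\Omega_{M/L}^*$ of $\pi^*T_L$. Its inverse image in $(T_M)_\infty$ is an extension of $N$ by $\Omega_{M/L}^*$, and therefore
$$P(M)\ge P(L)-\deg\Omega_{M/L}.$$
Multiply by $p-1$ and use (I.1.4). **q.e.d.**

**Proof of Proposition (II.1).** Fix $\varepsilon>0$, and let $L$ be any model. The strong filtration of $T_L$ has at most $n$ slopes, so one of the open intervals
$$(i\varepsilon,(i+1)\varepsilon),\qquad i=0,\dots,n,$$
contains none of them. Choose such an $i$, and let $N_L$ be the largest term of the filtration whose slopes are all at least $(i+1)\varepsilon$. The remaining slopes are at most $n\varepsilon$, hence
$$\deg N_L\ge P(L)-n^2\varepsilon .\tag{$*$}$$

Suppose $N_L$ is not defined over $L$. Then it is a non-zero proper subspace, and Lemma (II.2) applies with $\gamma\ge\varepsilon$. It gives a model $M$ with
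$$\kappa(M)\le\kappa(L)-(p-1)\varepsilon,$$
and the pair $L\subset M$ satisfies the hypotheses of Lemma (II.3).

Starting from $L_0$, repeat this step as long as possible. Since $\kappa\ge0$ on all models, we arrive after finitely many steps at a model $L$ over which $N_L$ is defined. Lemma (II.3), Inequality $(*)$ and Proposition (I.3.1) now give
$$\begin{aligned}(p-1)P(L_0)-\kappa(L_0)&\le(p-1)P(L)-\kappa(L)\\&\le(p-1)\deg N_L-\kappa(L)+(p-1)n^2\varepsilon\\&\le(p-1)n^2\varepsilon .\end{aligned}$$
Let $\varepsilon$ tend to zero. **q.e.d.**

**Proof of the Main Theorem.** Set $P:=P(L_0)$ and $\kappa:=K_X\cdot\alpha$, so that $0\le P\le\kappa/(p-1)$.

In Item 1, the subsheaf $Q^*\subset F^{e*}T_X$ is of the form $F^{e*}V$ for a subspace $V\subset(T_X)_\infty$. Thus
$$p^{-e}\deg Q=-\deg V\ge-P\ge-\frac{\kappa}{p-1}.$$

For Item 2, notice that $\mu^-(\Omega_X)=-\mu^+(T_X)\ge-P$. By (I.2.2) we get $\deg Q\ge-rmP$.

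For Item 3, let $V\subset(\Omega_X)_\infty$ be a subspace, and let $V^\perp\subset(T_X)_\infty$ be its annihilator. Then
$$\deg V=\kappa+\deg V^\perp\le\kappa+P\le\frac{p}{p-1}\,\kappa .\tag{II.4}$$
The right-hand side is non-negative, so it also bounds $\mu^+(\Omega_X)$. By (I.2.2) we get $\deg A\le\frac{mp}{p-1}\kappa$.

These inequalities hold for every movable class $\alpha$, which proves the three pseudo-effectivity statements. The last assertion holds because the sum of a big class and a pseudo-effective class is big. **q.e.d.**

## III. Applications and examples.

A torsion-free sheaf on $X$ is *strongly $\alpha$-semistable* if all its Frobenius pull-backs are $\alpha$-semistable, or equivalently if $\mu^+=\mu^-$. The bounds of [L1] for instability of Frobenius pull-backs involve the slopes of $\Omega_X$. On a non-uniruled variety the canonical degree suffices.

**(III.1) Proposition.** *Let $X$ be as in the Main Theorem, let $\alpha$ be a movable class, and let $E$ be an $\alpha$-semistable torsion-free sheaf of rank $r$ on $X$. Then*
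$$\mu^+(E)-\mu^-(E)\le\frac{r-1}{p-1}\,K_X\cdot\alpha .$$

**Proof.** No non-zero proper term of the strong filtration is defined over $L_0$, since it would destabilize $E$. By (II.2) and (I.1.2), consecutive slopes therefore differ by at most $K_X\cdot\alpha/(p-1)$. **q.e.d.**

**(III.2) Corollary.** *Let $X$ be as in the Main Theorem, and let $\alpha$ be a movable class with $K_X\cdot\alpha=0$. Then $T_X$ is strongly $\alpha$-semistable. Every $\alpha$-semistable sheaf is strongly $\alpha$-semistable, and tensor products of such sheaves are $\alpha$-semistable modulo torsion.*

**Proof.** We have $\deg T_X=0$, and $P(L_0)=0$ by (II.1). The other assertions follow from (III.1) and (I.2.2). **q.e.d.**

For $K_X\equiv0$ this removes both the bound on $p$ in [L2, Cor. 3.3] and the assumption of resolution in [BPZ, Rem. 1.7(c)]. Next we adapt Miyaoka's argument [Mi2] for the second Chern class.

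**(III.3) Proposition.** *Let $X$ be a smooth non-uniruled projective variety of dimension $n\ge2$ with $K_X$ nef, and let $H_1,\dots,H_{n-2}$ be nef divisors. Then*
$$\Big(c_2(X)+\frac{p}{(p-1)^2}\,K_X^2\Big)\cdot H_1\cdots H_{n-2}\ge0 .$$

**Proof.** By continuity we may assume that the $H_j$ are ample $\mathbf Q$-divisors. We omit the factor $H_1\cdots H_{n-2}$ from intersection numbers. Let $D:=K_X+\varepsilon H$, with $H$ ample and $\varepsilon>0$ rational, and let $\alpha:=D\cdot H_1\cdots H_{n-2}$. Then $0\le\kappa:=K_X\cdot D\le D^2$.

For $e$ large the strong filtration of $F^{e*}\Omega_X$ is defined over $L_0$. It extends to a filtration on all of $X$ whose quotients $G_i$ are torsion-free and strongly semistable. Write $r_i:=\operatorname{rk}G_i$ and $c_1(G_i)=p^eg_i$. Bogomolov's inequality for strongly semistable sheaves [L1, Th. 3.2] says that $2ch_2(G_i)\le c_1(G_i)^2/r_i$. Summing over $i$ and applying the Hodge index theorem, we get
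$$K_X^2-2c_2(X)\le\sum_i\frac{g_i^2}{r_i}\le\frac1{D^2}\sum_i(g_i\cdot D)^2 .$$
By (II.1) the sum of the negative numbers $g_i\cdot D$ is at least $-\kappa/(p-1)$. By (II.4) the sum of the positive ones is at most $p\kappa/(p-1)$. Hence
$$K_X^2-2c_2(X)\le\frac{p^2+1}{(p-1)^2}\,\frac{\kappa^2}{D^2}\le\frac{p^2+1}{(p-1)^2}\,K_X\cdot D .$$
The result follows as $\varepsilon\to0$. **q.e.d.**

In particular a smooth non-uniruled threefold whose canonical class is nef and not big satisfies $K_X\cdot c_2(X)\ge0$, that is $\chi(\mathcal O_X)\le0$.

**(III.4) Corollary.** *Let $X$ be a smooth non-uniruled projective variety.*

1. *If $X$ carries a non-zero jet differential vanishing on an ample divisor, for instance if $\Omega_X$ is big, then $K_X$ is big.*
2. *Let $\Delta$ be a simple normal crossing divisor. If a tensor or symmetric power of $\Omega_X(\log\Delta)$ contains a big line bundle, then $K_X+\Delta$ is big.*

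**Proof.** Jet differentials are the homogeneous functions on the jet schemes of $X$. Those of given order $j$ and given weight form a vector bundle, which has a filtration with quotients of the form $S^{l_1}\Omega_X\otimes\dots\otimes S^{l_j}\Omega_X$. One of these quotients receives a non-zero map from an ample line bundle, so Item 3 of the Main Theorem applies.

For the second assertion we use $T_X(-\log\Delta)\subset T_X$. As in (II.4), every subspace of $\Omega_X(\log\Delta)_\infty$ has degree at most
$$(K_X+\Delta)\cdot\alpha+P(L_0)\le\frac p{p-1}(K_X+\Delta)\cdot\alpha .$$
We conclude by (I.2.2) as before. **q.e.d.**

The examples below are cyclic covers, as in [Ko1]. Let $Y$ be a smooth projective variety of dimension $n\ge2$, let $B$ be a very ample line bundle, and let $s\in H^0(B^p)$ be general. Let $\pi\colon X\to Y$ be the hypersurface $z^p=s$ in the total space of $B$. Its singular points lie over the finitely many zeros of $ds\in H^0(\Omega_Y\otimes B^p)$. Hence $X$ is normal, and it is $\mathbf Q$-factorial because $\pi$ is finite and purely inseparable. The quotient $Q:=\Omega_{X/Y}$ of $\Omega_X$ is isomorphic to $\pi^*B^{-1}$, and
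$$K_X=\pi^*\big(K_Y+(p-1)B\big).$$

**(III.5) Example.** Let $Y$ be an abelian variety. Then $X$ is not uniruled, $K_X$ is ample, and
$$c_1(Q)+\frac1{p-1}K_X=0 .$$
Thus the constant in Item 1 cannot be lowered. To get smooth examples, take $n=2$, resolve $X$, and multiply by an abelian variety. Let $\alpha$ be the class of a general hyperplane section of the singular surface, lifted to the resolution and multiplied by a point. It is movable, and on it the same equality holds with $K\cdot\alpha>0$.

**(III.6) Example.** Let $Y=\mathbf P^n$ and $B=\mathcal O(d)$, and let $H:=\pi^*\mathcal O(1)$. Then
$$c_1(Q)+\frac{1}{p-1}K_X=-\frac{n+1}{p-1}\,H,$$
although $K_X$ is ample for large $d$. If instead $n+1=(p-1)d$, then $K_X$ is trivial, while $\bigwedge^{n-1}\Omega_X\cong T_X$ contains the ample line bundle $Q^*$ on the smooth locus. So Items 1 and 3 both fail for uniruled varieties with pseudo-effective canonical class.

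## IV. Appendix.

It remains to prove Propositions (I.2.2) and (I.1.2).

**Proof of Proposition (I.2.2).** We follow the method of [RR]. Passing to exterior powers of $R$, it suffices to bound the degree of a line $\ell=\mathbf Lv$ in $R(E,E')_\infty$.

The vector $v$ is unstable for $GL(E_\infty)\times GL(E'_\infty)$, because the scalars act with positive weight. We measure one-parameter subgroups by the Euclidean norm of their weights. Since $\mathbf L$ is perfect, $v$ has an optimal destabilizing one-parameter subgroup $\lambda$ defined over $\mathbf L$ [Ke, Th. 4.2]. Let
$$E_\infty=\bigoplus_tE_t,\qquad E'_\infty=\bigoplus_tE'_t,\qquad R=\bigoplus_jR_j$$
be the weight decompositions, and write $v=v_j+v_{j+1}+\cdots$ with $v_j\neq0$.

By [RR, Prop. 1.12] there are a rational number $c>0$ and a homogeneous polynomial $\Phi$ of degree $d>0$ on $R_j$ such that $\Phi(v_j)\ne0$ and
$$\Phi(gx)=\prod_t\det(g|_{E_t})^{ct}\,\prod_t\det(g|_{E'_t})^{ct}\cdot\Phi(x)$$
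for all $g$ in the centralizer of $\lambda$. In bases which diagonalize $\lambda$, the centralizer and its representation $R_j$ are defined over $k$. Semi-invariants commute with extension of the ground field, so we may take $\Phi$ with coefficients in $k$.

On the diagonal torus the above character is a sum of $d$ weights of $R$. Since $R$ is polynomial of bidegree $(a,b)$, only weights $t\ge0$ occur, and
$$c\sum_tt\dim E_t=da,\qquad c\sum_tt\dim E'_t=db .$$

Pass to a model over which $\ell$ and the filtrations $E_{\ge t}$, $E'_{\ge t}$ are defined. Near a point of codimension one, choose frames adapted to the saturated filtrations. A local generator of $\ell$ has regular coordinates and lies in $R_{\ge j}$. Projecting it to $R_{\ge j}/R_{>j}$ and applying $\Phi$, we get a regular function. By the transformation rule, these functions define a non-zero map
$$\ell^{\otimes d}\to\bigotimes_t(\det\operatorname{gr}_tE)^{ct}\otimes\bigotimes_t(\det\operatorname{gr}_tE')^{ct}.$$
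Taking degrees and summing by parts,
$$\begin{aligned}d\deg\ell&\le c\sum_{t\ge1}\big(\deg E_{\ge t}+\deg E'_{\ge t}\big)\\&\le c\sum_{t\ge1}\big(\mu^+(E)\dim E_{\ge t}+\mu^+(E')\dim E'_{\ge t}\big)\\&=d\,\big(a\mu^+(E)+b\mu^+(E')\big).\end{aligned}$$
**q.e.d.**

For smooth varieties Proposition (I.1.2) is the theorem of [BDPP], extended to characteristic $p$ in [FL]. In the singular case the covering curves may pass through singular points, and we must estimate how many deformations are lost there. We do this by Néron's smoothening process [BLR, Ch. 3].

Let $Y$ be a normal projective variety of dimension $n$ with $K_Y$ $\mathbf Q$-Cartier. Let $J$ be the $n$-th Fitting ideal of $\Omega_Y$; its zero set is the singular locus.

**(IV.1) Lemma.** *Let $C$ be a smooth projective curve of genus $g$, and let $f\colon C\to Y$ be a morphism taking a point $c\in C$ to a smooth point. Let $\Delta$ be the divisor on $C$ defined by $J\cdot\mathcal O_C$. If*
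$$-\deg f^*K_Y-n\deg\Delta-ng>0,$$
*then $f$ moves in a non-constant family of morphisms taking $c$ to $f(c)$.*

**Proof.** Regard $f$ as a section $\sigma$ of $Z:=C\times Y\to C$. Let $Z'\to Z$ be the affine blow-up of $\sigma(\Delta)$ along the divisor $\Delta\times Y$. Explicitly, let $u$ be a parameter at a point where $\Delta$ has multiplicity $e>0$. Embed $Z$ locally in affine $N$-space over $C$, with coordinates $x_1,\dots,x_N$ vanishing along $\sigma$. Then $Z'$ is obtained by adjoining the functions $x'_i:=x_i/u^e$. It is integral and quasi-projective of dimension $n+1$, and $\sigma$ lifts to a section $\sigma'$.

We claim that $Z'\to C$ is smooth along $\sigma'$. The linear parts of the local equations of $Z$ give a presentation of $f^*\Omega_Y$. Let $u^{e_1},\dots,u^{e_{N-n}}$ be its non-zero invariant factors, so that $\sum e_i=e$. After a linear change of coordinates, the ideal of $Z$ contains elements
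$$u^{e_i}x_i+(\text{terms of order}\ge2\text{ in }x),\qquad i=1,\dots,N-n .$$
Substitute $x=u^ex'$ and divide by $u^{e+e_i}$. Since $e\ge e_i$, we obtain elements
$$x'_i+(\text{terms of order}\ge2\text{ in }x')$$
of the ideal of $Z'$. Near $\sigma'$ they define a scheme which is smooth of relative dimension $n$ over $C$. It contains $Z'$, and the two agree near $\sigma'$ for reasons of dimension. This proves the claim.

The conormal bundle $\mathcal N^*$ of $\sigma'$ is generated by the $dx_i/u^e$, hence
$$\mathcal N^*\cong(f^*\Omega_Y/\text{torsion})(\Delta).$$
For $m$ sufficiently divisible, the natural map $(\bigwedge^n\Omega_Y)^{\otimes m}\to\mathcal O_Y(mK_Y)$ shows that $\deg(f^*\Omega_Y/\text{torsion})\le\deg f^*K_Y$. Therefore
$$\chi(\mathcal N(-c))=\deg\mathcal N-ng\ge-\deg f^*K_Y-n\deg\Delta-ng>0 .$$
The scheme of sections of $Z'\to C$ through $\sigma'(c)$ has dimension at least $\chi(\mathcal N(-c))$ at $\sigma'$ [Ko2, Th. II.1.7]. Distinct sections give distinct morphisms $C\to Y$, since $Z'=Z$ over $C-\Delta$. **q.e.d.**

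**Proof of Proposition (I.1.2).** Suppose that $Y$ is $\mathbf Q$-factorial and that $K_Y$ is not pseudo-effective. Let $\nu\colon Y'\to Y$ be the normalized blow-up of $J$, and write $J\cdot\mathcal O_{Y'}=\mathcal O_{Y'}(-G)$. Since $Y$ is normal, $G$ is exceptional.

The divisor $D:=\nu^*K_Y+nG$ is not pseudo-effective. Otherwise $D+\varepsilon H$ would be $\mathbf Q$-linearly equivalent to an effective divisor, for $H$ ample and every rational $\varepsilon>0$. The same would then hold for its push-forward $K_Y+\varepsilon\nu_*H$, and $K_Y$ would be pseudo-effective.

A $\mathbf Q$-Cartier divisor on a projective variety which is not pseudo-effective has negative degree on some covering family of irreducible curves. This is the duality theorem of [BDPP], valid in every characteristic by [FL, Th. 2.22]. Choose such a family for $D$. Uniruledness is unaffected by extending the algebraically closed ground field, so we may now assume that $k$ is uncountable.

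Let $y\in Y$ be a general point. Normalizing a member of the family, we get a non-constant morphism $f\colon C\to Y$ and a point $c\in C$ with $f(c)=y$ and
$$\deg f^*K_Y+n\deg\Delta<0 .$$
Precomposing $f$ with a $k$-linear Frobenius of degree $q$ multiplies the left-hand side by $q$, and does not change the genus of the source. So for $q$ large Lemma (IV.1) applies.

By Mori's bend-and-break lemma [KM, Cor. 1.7], a morphism from a curve of positive genus to a proper variety which moves while fixing the image of one point yields a rational curve through that image. If $C$ has genus zero, $f(C)$ is already such a curve. Thus a rational curve passes through the general point of $Y$. Since $k$ is uncountable, $Y$ is uniruled. **q.e.d.**

## References.

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell. *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013), 201–248.

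[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud. *Néron models*, Springer, 1990.

[BPZ] J. Baudin, Zs. Patakfalvi, Y. Zhang. *Hyperbolicity of moduli spaces of K-trivial varieties in positive characteristic*, preprint, arXiv:2612.50888.

[CP] F. Campana, M. Păun. *Foliations with positive slopes and birational stability of orbifold cotangent bundles*, Publ. Math. IHÉS 129 (2019), 1–49.

[E] T. Ekedahl. *Foliations and inseparable morphisms*, Proc. Sympos. Pure Math. 46, Part 2 (1987), 139–149.

[FL] M. Fulger, B. Lehmann. *Zariski decompositions of numerical cycle classes*, J. Algebraic Geom. 26 (2017), 43–106.

[GKP] D. Greb, S. Kebekus, T. Peternell. *Movable curves and semistable sheaves*, Int. Math. Res. Not. (2016), 536–570.

[Ke] G. Kempf. *Instability in invariant theory*, Ann. of Math. 108 (1978), 299–316.

[Ko1] J. Kollár. *Nonrational hypersurfaces*, J. Amer. Math. Soc. 8 (1995), 241–249.

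[Ko2] J. Kollár. *Rational curves on algebraic varieties*, Springer, 1996.

[KM] J. Kollár, S. Mori. *Birational geometry of algebraic varieties*, Cambridge University Press, 1998.

[L1] A. Langer. *Semistable sheaves in positive characteristic*, Ann. of Math. 159 (2004), 251–276.

[L2] A. Langer. *Generic positivity and foliations in positive characteristic*, Adv. Math. 277 (2015), 1–23.

[Mi1] Y. Miyaoka. *Deformations of a morphism along a foliation and applications*, Proc. Sympos. Pure Math. 46, Part 1 (1987), 245–268.

[Mi2] Y. Miyaoka. *The Chern classes and Kodaira dimension of a minimal variety*, Adv. Stud. Pure Math. 10 (1987), 449–476.

[RR] S. Ramanan, A. Ramanathan. *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984), 269–291.

[S1] N. I. Shepherd-Barron. *Unstable vector bundles and linear systems on surfaces in characteristic p*, Invent. Math. 106 (1991), 243–262.

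[S2] N. I. Shepherd-Barron. *Miyaoka's theorems on the generic seminegativity of $T_X$ and on the Kodaira dimension of minimal regular threefolds*, Astérisque 211 (1992), 103–114.
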